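# Multiple closed characteristics on non-degenerate symmetric star-shaped hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a smooth compact star-shaped hypersurface in ${\bf R}^{2n}$ which is non-degenerate and symmetric with respect to the origin. We prove that $\Sigma$ carries at least $\min\{n,9\}$ geometrically distinct closed characteristics. No convexity, pinching or index condition is imposed. Hence the multiplicity conjecture holds for these hypersurfaces when $2n\le 18$, and in this range the bound is sharp. For every $n$, there are at least $n$ closed characteristics unless $\Sigma$ carries two pairs of non-symmetric closed characteristics of even Viterbo index and two pairs of odd Viterbo index.

## 1. Introduction and main results

Many lower bounds for the number of closed characteristics are obtained by inserting the common index jump theorem of Long and Zhu [LoZ] into the Morse inequalities. On a star-shaped hypersurface this method needs a hypothesis on the indices. An orbit of small mean index has many iterates in each degree, and these may cancel the iterates of other orbits. In this paper we use Smith theory to show that on a centrally symmetric hypersurface such a cancellation requires many orbits. Below that threshold no index hypothesis is needed.

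Let $\Sigma\subset{\bf R}^{2n}$, $n\ge2$, be a smooth compact hypersurface which every ray from the origin meets once and transversally. Let $H$ be the positively 2-homogeneous function with $\Sigma=H^{-1}(1)$, and let $J$ be the standard symplectic matrix. A *closed characteristic* is a periodic solution of $\dot y=J\nabla H(y)$ on $\Sigma$. It is *prime* when taken with its minimal period $\tau_y$, and $y^m$ denotes its $m$-th iterate. We write ${\cal T}(\Sigma)$ for the set of prime closed characteristics modulo time shifts. We call $\Sigma$ *non-degenerate* if no linearized Poincaré map has a root of unity as an eigenvalue.

The multiplicity conjecture states that
$$ {}^\#{\cal T}(\Sigma)\ge n. \tag{1.1}$$
Rabinowitz [Rab] found one closed characteristic in 1978, and the case $n=2$ is known (cf. [CGH]). Long and Zhu [LoZ] proved (1.1) for non-degenerate convex hypersurfaces. Çineli, Ginzburg and Gürel [CGG1] proved it for all dynamically convex ones.

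In the non-degenerate case convexity has been replaced by weaker index conditions in [GuK], [GGM] and [DLLW]. Recently Fan and Zhao [FaZ] replaced it by a lower bound on the mean indices. Without an index condition, the bound in the literature for non-degenerate hypersurfaces is the bound $2$ of Hu and Long [HuL] (cf. the introduction of [CGG2]).

The hypersurface is *symmetric* if $\Sigma=-\Sigma$. A closed characteristic $y$ on it is *symmetric* if $y({\bf R})=-y({\bf R})$. The others come in *non-symmetric pairs* $\{y,-y\}$. For symmetric hypersurfaces, (1.1) was proved by Girardi [Gir] under a pinching condition, and by Liu, Long and Zhu [LLZ] under convexity. We prove the following result, which uses neither assumption.

**Theorem 1.1.** *Every non-degenerate symmetric star-shaped hypersurface $\Sigma\subset{\bf R}^{2n}$ satisfies*
$$ {}^\#{\cal T}(\Sigma)\ge\min\{n,9\}.$$
*In particular, (1.1) holds for these hypersurfaces when $n\le9$.*

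Irrational ellipsoids show that the bound is sharp for $n\le 9$. Call $y\in{\cal T}(\Sigma)$ *even* or *odd* according to the parity of its Viterbo index, which is recalled in Section 2. Theorem 1.1 follows from a statement valid in all dimensions.

**Theorem 1.2.** *Let $\Sigma\subset{\bf R}^{2n}$ be a non-degenerate symmetric star-shaped hypersurface. Suppose that $\Sigma$ carries at most one even non-symmetric pair, or at most one odd non-symmetric pair. Then ${}^\#{\cal T}(\Sigma)\ge n$.*

We outline the proof. Assume that ${\cal T}(\Sigma)$ is finite. By the criterion of [FaZ], it suffices to show that all mean indices are positive and that those of the odd orbits are at least $1$.

**Step 1.** We study the sets on which the dual action functional of $tH$ is negative. The torsion of their ${\bf Z}_2$-equivariant cohomology is bounded independently of $t$. The Smith inequality then shows that the anti-periodic problem is perfect on arbitrarily long intervals of $t$. This controls the symmetric orbits.

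**Step 2.** For a large prime $p$, we split the mod $p$ cohomology of the periodic problem into the two eigenspaces of $z\mapsto-z$. On suitable long intervals, each good iterate raises the degree of one generator by $2$. By Step 1, for each parity there is an eigenspace in which no symmetric orbit of that parity appears.

**Step 3.** If the generators of one parity are moved by a single orbit, then the oscillating part of its index sequence has bounded sums. A small divisor argument shows that there is only one such generator. This gives the required bound on the mean indices.

The use of the Smith inequality together with a uniform bound goes back to Shelukhin [She]. Passing from a maximum of the rank to long intervals of constant rank is an idea of [CGG1]. Lemma 3.2 is a version of the uniform vanishing theorem of Ginzburg and Shon [GiS]. Lemma 3.3 uses the finite codimension argument of Givental [Giv], and is analogous to the bounds on the boundary depth in [She] and [All].

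**Remark 1.3.** We do not prove (1.1) for all non-degenerate symmetric hypersurfaces when $n\ge10$, and we do not treat degenerate or non-symmetric hypersurfaces. Remark 4.3 shows where the argument stops.

We write $[a]$ and $\{a\}$ for the integer and fractional parts of $a\in{\bf R}$, and $\|a\|$ for its distance to ${\bf Z}$. We put $e(a)=e^{2\pi\sqrt{-1}a}$. The field with $p$ elements is ${\bf F}_p$, and the cyclic group of order $p$ is ${\bf Z}_p$. For the Smith inequality, the localization theorem and the equivariant Künneth formula we refer to [AlP].

## 2. Morse theory of closed characteristics

Both theorems are trivial when ${\cal T}(\Sigma)$ is infinite. So from now on we assume:

**(F)** *$\Sigma$ is symmetric and non-degenerate, and $q={}^\#{\cal T}(\Sigma)$ is finite.*

### 2.1 Indices and a counting criterion

Let $\mu(y^m)$ be the Conley–Zehnder index of the transverse linearized flow, and let $\hat i(y)$ be the mean index. The *Viterbo index* is $i(y^m)=\mu(y^m)-n-1$. By the precise iteration formula (cf. Theorem 9.3.1 of [Lon]), there are irrational numbers $\theta_j=\theta_j(y)$, at most $n-1$ of them, such that
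$$\mu(y^m)=m\,\hat i(y)+\sum_j\bigl(1-2\{m\theta_j\}\bigr). \tag{2.1}$$

The iterate $y^m$ is *good* if $i(y^m)\equiv i(y)\pmod 2$. Either all iterates of $y$ are good, or exactly those with odd $m$ are good. We put $\kappa_y=1$ in the first case and $\kappa_y=2$ in the second.

**Theorem 2.1.** (Fan–Zhao, Theorem 1.1 of [FaZ]) *Suppose that $\hat i(y)>0$ for all $y\in{\cal T}(\Sigma)$, and that $\hat i(y)\ge1$ for all odd $y$. Then $q\ge n$.*

**Proof.** We recall their argument for completeness. Let $M(j)$ be the number of good iterates with $\mu=j$. The Morse relations of [Vit] and [LLW] read
$$M(j)=b(j)+R(j)+R(j-1).$$
Here $R(j)\ge0$ are integers, $b(j)=1$ for $j=n+1,n+3,\dots$, and $b(j)=0$ otherwise. By (2.1), $R(j)=0$ for $j\le-n$.

Let $a$ and $c$ be the numbers of even and of odd orbits with $\kappa_y=1$. Let $c'$ be the number of odd orbits with $\kappa_y=2$. Among all $k\ge n$ with $k\equiv n\pmod2$, choose one which minimizes $R(k-1)$.

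For any $\bar m$, the enhanced common index jump theorem (Theorem 3.5 of [DLW]) gives arbitrarily large integers $N$ and $m_y$ such that
$$\mu(y^{2m_y\pm m})=2N\pm\mu(y^m)\quad(1\le m\le\bar m),\qquad|\mu(y^{2m_y})-2N|\le n-1.$$
If $\bar m$ is large, this and (2.1) yield
$$M(2N+j)=M(j)+M(-j)+Z(j),\qquad |j|<k,$$
where $Z(j)$ counts the good iterates $y^{2m_y}$ of index $2N+j$. Multiply by $(-1)^{j-n-1}$ and sum over $|j|<k$. We obtain
$$R(2N+k-1)+R(2N-k)=2R(k-1)-(n-a+c).$$

By minimality, $R(k-1)\ge n-a+c$. Hence $M(j)\ge R(j-1)\ge n-a+c$ for all $j\ge n$ with $j\equiv n\pmod 2$. The average of $M(j)$ over these $j$ is
$$\sum_{y\ \rm odd}\frac{2}{\kappa_y\hat i(y)}\le 2c+c'.$$
Therefore $q\ge a+c+c'\ge n$. ∎

Let $y$ be symmetric. Then $y(s+\tau_y/2)=-y(s)$, so the linearized system along $y$ has period $\tau_y/2$. Let $\gamma$ be its fundamental solution on $[0,\tau_y/2]$. As in [LiL], we put $\bar i(y^{2m-1})=i_{-1}(\gamma^{2m-1})$, where $i_\omega$ is the $\omega$-index of [Lon]. The Bott-type formula gives
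$$\bar i(y^{2m-1})=m\,\hat i(y)+O(1),\qquad \bar i(y^{2m-1})\equiv\bar i(y)\pmod 2. \tag{2.2}$$

### 2.2 The homogeneous dual action functional

Fix $K>0$ with $K\notin\pi{\bf Q}$, and an interval $[0,l]$ with $l\in\{1,2\}$. By a *Hamiltonian* we mean a function
$$G(s,z)=\alpha(s)H(z)+\alpha'(s)|z|^2,$$
where $\alpha$ and $\alpha'$ are step functions and $\nabla G(s,\cdot)$ has Lipschitz constant less than $K$. Then $G_K=G+\frac K2|z|^2$ is strictly convex in $z$. We denote its Fenchel dual by $G_K^*$.

We use either the periodic or the anti-periodic boundary condition $z(l)=\pm z(0)$. In both cases $A=-J\frac d{ds}+K$ has a compact self-adjoint inverse on $L=L^2([0,l],{\bf R}^{2n})$. Define
$$\Psi_G(u)=\int_0^l\Bigl(G_K^*(s,u)-\tfrac12A^{-1}u\cdot u\Bigr)ds,\qquad U(G)=\{u\in L\mid\Psi_G(u)<0\}.$$

The functional $\Psi_G$ is even and 2-homogeneous. Its critical points are the functions $Az$, where $z$ solves $\dot z=J\nabla G(s,z)$ with the chosen boundary condition. We call $G$ *regular* if $z=0$ is the only solution. Note that $G\le G'$ implies $U(G)\subset U(G')$. The group ${\bf Z}_2$ acts by $u\mapsto-u$.

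We use the usual finite dimensional reduction (cf. [Vit], [LLW], [LiL]). Let $E$ be the sum of the eigenspaces of $A$ with eigenvalues in $[-3K,3K]$. The convexity modulus of $G_K^*$ is at least $1/(2K)$, so $\Psi_G$ is strictly convex on each coset of $E^\perp$. Put
$$\psi_G(\xi)=\min_{\eta\in E^\perp}\Psi_G(\xi+\eta),\qquad Y(G)=\{\xi\in E\mid|\xi|=1,\ \psi_G(\xi)<0\}.$$

The function $\psi_G$ is $C^1$, and it depends continuously on $G$ in the $C^1$ topology on the unit sphere. Moving along segments to the minimizers shows that $U(G)\simeq Y(G)$. This equivalence respects all the symmetries used below. If $G$ is regular, then $0$ is a regular value of $\psi_G$ on the unit sphere. So $Y(G)$ is the interior of a compact manifold with boundary.

**Lemma 2.2.** *Let $G^\sigma\le\tilde G^\sigma$, $\sigma\in[0,1]$, be continuous paths of regular Hamiltonians. Then the restriction map*
$$H^*(L,U(\tilde G^\sigma))\to H^*(L,U(G^\sigma))$$
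*is independent of $\sigma$ up to isomorphism. The same holds in ${\bf Z}_2$-equivariant cohomology.*

**Proof.** Let $G$ be regular, let $\delta>0$ be small, and let $G'$ be close enough to $G$. An invariant vector field transverse to $\partial Y(G)$ is transverse to all nearby boundaries. Hence the inclusions
$$U(G-\delta|z|^2)\subset U(G')\subset U(G+\delta|z|^2)$$
are equivariant homotopy equivalences. For $\sigma$ near $\sigma_0$, the map in question is therefore isomorphic to the one induced by $U(G^{\sigma_0}-\delta|z|^2)\subset U(\tilde G^{\sigma_0}+\delta|z|^2)$. ∎

Let $\Lambda\ge2$ be a Lipschitz constant of $\nabla H$. We call $(K,t)$ *admissible* if $K\notin\pi{\bf Q}$ and $K>2\Lambda t>0$. For $G=tH$ on $[0,1]$ we write $\Psi^\pm_{K,t}$, $U^\pm_{K,t}$ and $Y^\pm_{K,t}$, where the sign is that of the boundary condition. We omit $K$ when it is fixed.

We call $t$ *regular* if $tH$ is regular, and *critical* otherwise. The critical values of the periodic problem are the numbers $m\tau_y$. Those of the anti-periodic problem are the numbers $(2m-1)\tau_y/2$ with $y$ symmetric.

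For small $t$, the linear path from $tH$ to $t|z|^2$ is regular, since the periods of non-constant orbits are bounded below along it. The dual functional of $t|z|^2$ is a quadratic form invariant under $J$. Thus
$$(L,U^\pm_t)\simeq({\bf R}^d,{\bf R}^d\setminus0)\quad\text{with $d$ even, for small $t$.} \tag{2.3}$$

Time shifts give a circle action which preserves $\Psi_t^\pm$. Consider the subspace of $L^2({\bf R}/{\bf Z})$ on which $u(s+1/k)=\pm u(s)$. After rescaling time, the restriction of $\Psi^+_{kK,kt}$ to it becomes $\frac1k\Psi^\pm_{K,t}$, and the spaces $E$ correspond. Hence
$$\{\xi\in Y^+_{kK,kt}\mid\xi(\cdot+1/k)=\pm\xi\}\cong Y^\pm_{K,t}. \tag{2.4}$$

**Lemma 2.3.** *Let $t<t'$ be regular, with $(K,t')$ admissible and exactly one critical value $t_0$ between them. Equivariantly and up to homotopy, $Y^\pm_{t'}$ is obtained from $Y_t^\pm$ by attaching one disc bundle over a circle for each iterate with critical value $t_0$. The rank of this bundle is $d_+(K)+i(y^m)$ in the periodic case, and $d_-(K)+\bar i(y^{2m-1})$ in the anti-periodic case. The integers $d_\pm(K)$ are even.*

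**Proof.** We have $\partial_t\psi_t<0$ on the unit sphere. So the equation $\psi_t(\xi)=0$ defines a $C^1$ function $t(\xi)$ between the two boundaries, and the sets $Y_t$ are its sublevel sets. Its critical circles correspond to the iterates.

At a minimizer $u$, the curve $z=\nabla G_K^*(u)$ lies in $A^{-1}u+E$. It therefore depends continuously on $(t,\xi)$ in the uniform norm. Near a critical circle it avoids the origin, and the implicit function theorem shows that $\psi$ is smooth there.

By non-degeneracy, the kernel of the Hessian of $\psi_{t_0}$ is spanned by the radial direction and the tangent to the circle. Thus $t(\xi)$ is Morse–Bott. Its index is the Morse index of the dual quadratic form of the linearized system. The stated values are the standard formulae for this index (cf. [Vit] and [LLW], and Theorem 2.8 of [LiL]). The lemma now follows from equivariant Morse theory. ∎

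## 3. Smith theory for the dual action functional

### 3.1 Two uniform bounds

Put ${\cal H}(G)=H^*_{{\bf Z}_2}(L,U(G);{\bf F}_2)$. This is a module over $H^*(B{\bf Z}_2;{\bf F}_2)={\bf F}_2[h]$. If $G$ is regular, the exact sequence of the pair shows that ${\cal H}(G)$ is finitely generated of rank one. Its torsion submodule is isomorphic to
$${\rm coker}\bigl({\bf F}_2[h]\to H^*(Y(G)/{\bf Z}_2;{\bf F}_2)\bigr). \tag{3.1}$$
For $G=tH$ we denote the dimension of (3.1) by $\beta^\pm(K,t)$.

**Lemma 3.1.** *Let $f$ and $f'$ be continuous, even, 2-homogeneous functions on Hilbert spaces $V$ and $V'$. Then the pairs*
$$(V\times V',\{f+f'<0\})\qquad\text{and}\qquad(V,\{f<0\})\times(V',\{f'<0\})$$
*have the same ordinary and ${\bf Z}_2$-equivariant cohomology.*

**Proof.** In $V\times V'$ we have $\{f+f'<0\}\subset\{f<0\}\cup\{f'<0\}$. Cover each of these two sets by the part where $f<0$ and the part where $f'<0$. The two parts have the same intersection in both cases. Shrinking the second variable retracts both first parts onto $\{f<0\}\times0$. The second parts are treated in the same way. The Mayer–Vietoris sequence gives the claim. ∎

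**Lemma 3.2.** *There is a constant $C>0$, depending only on $\Sigma$, with the following property. Let $t'\ge t+C$, with $t$ and $t'$ regular and $(K,t')$ admissible. Then restriction from $t'$ to $t$ vanishes on $H^*(L,U^\pm_{t'})$ with coefficients in any field, and it maps ${\cal H}(t'H)$ into $h\,{\cal H}(tH)$.*

**Proof.** Let $G_0=G_1=2tH$ on $[0,\frac12]$. On $(\frac12,1]$ let $G_0=0$ and $G_1=2(t'-t)H$. The linear path from $(tH,t'H)$ to $(G_0,G_1)$ preserves the order and both time-one maps. By Lemma 2.2, we may work with $U(G_0)\subset U(G_1)$.

Fix a smooth curve $w$ supported in $(\frac12,1)$ such that $b=-J\dot w$ satisfies $\langle b,w\rangle>0$. Choose $\lambda$ and then $C$ so that
$$c_0=\tfrac12\langle b,w\rangle-\frac{|b|_{L^2}^2}{2\lambda}>0,\qquad 2CH\ge\frac\lambda2|z|^2.$$

Put $v=Aw=b+Kw$ and $x=u+\sigma v$, where $\sigma\in{\bf R}$. With norms and products taken in $L^2([\frac12,1])$, we have
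$$\begin{aligned}
\Psi_{G_1}(u+\sigma v)-\Psi_{G_0}(u)
&\le\frac{|x|^2}{2(K+\lambda)}-\frac{|u|^2}{2K}-\sigma\langle u,w\rangle-\frac{\sigma^2}2\langle v,w\rangle\\
&=-\frac{\lambda|x|^2}{2K(K+\lambda)}+\frac\sigma K\langle x,b\rangle-\sigma^2\Bigl(\frac{|b|^2}{2K}+\frac{\langle b,w\rangle}2\Bigr)\\
&\le-c_0\sigma^2.
\end{aligned}$$
The last inequality is obtained by maximizing over $x$.

So the inclusion of pairs factors equivariantly as
$$(L,U(G_0))\longrightarrow\bigl(L\times{\bf R},\{\Psi_{G_0}(u)-c_0\sigma^2<0\}\bigr)\longrightarrow(L,U(G_1)),$$
through the maps $u\mapsto(u,0)$ and $(u,\sigma)\mapsto u+\sigma v$. By Lemma 3.1 and the Thom isomorphism, the first map induces multiplication by the Euler class of ${\bf R}$. This class is $0$ in ordinary cohomology and $h$ in equivariant cohomology. ∎

**Lemma 3.3.** *The numbers $\beta^+(K,t)$ are bounded as $(K,t)$ ranges over all admissible pairs with $t$ regular.*

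**Proof.** We carry out the proof in two steps.

**Step 1.** *The torsion of ${\cal H}(tH)$ is annihilated by $h^{4n}$.*

Choose a small $\delta>0$ such that $t-\delta$ is regular. Let $G=tH$ on $[0,1]$ and $G'=-(t-\delta)H$ on $[1,2]$, and let $G''$ be their concatenation on $[0,2]$. All three carry periodic boundary conditions. In $L=L^2([0,1])\oplus L^2([1,2])$ consider
$$U_1=\{\Psi_G+\Psi_{G'}<0\},\qquad U_2=U(G'').$$

Concatenating $(\sigma+\delta)H$ with $-\sigma H$, for $0\le\sigma\le t-\delta$, gives a path of regular Hamiltonians. At $\sigma=0$ it can be continued to a quadratic Hamiltonian, as in (2.3). So $H^*_{{\bf Z}_2}(L,U_2)$ is a free module.

Let $V\subset L$ consist of the pairs $(u,u')$ with $(A^{-1}u)(0)=(A^{-1}u')(1)$. This is a closed subspace of codimension $2n$. On $V$ the two loops $A^{-1}u$ and $A^{-1}u'$ join to form a 2-periodic loop. Therefore $\Psi_{G''}=\Psi_G+\Psi_{G'}$ on $V$, and $U_1\cap V=U_2\cap V$.

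For $j=1,2$, let $\iota_j^*$ be the restriction from $(L,U_j)$ to $(V,U_j\cap V)$. Let $\iota_{j!}$ be the Gysin map
$$H_{{\bf Z}_2}^{*-2n}(V,U_j\cap V)\cong H^*_{{\bf Z}_2}\bigl(L,U_j\cup(L\setminus V)\bigr)\longrightarrow H^*_{{\bf Z}_2}(L,U_j).$$
Both $\iota_j^*\iota_{j!}$ and $\iota_{j!}\iota_j^*$ are multiplication by the Euler class $h^{2n}$ of $L/V$. Hence on $H^*_{{\bf Z}_2}(L,U_1)$ we have
$$h^{4n}=\iota_{1!}\,\iota_2^*\,\iota_{2!}\,\iota_1^*.$$
The right side factors through a free module, so it vanishes on torsion.

By Lemma 3.1 and the Künneth formula over the principal ideal domain ${\bf F}_2[h]$, the module ${\cal H}(G)\otimes_{{\bf F}_2[h]}{\cal H}(G')$ embeds in $H^*_{{\bf Z}_2}(L,U_1)$. Since ${\cal H}(G')$ has a free summand, ${\cal H}(G)$ embeds there too. This proves Step 1.

**Step 2.** *The bound.*

Put $C'=4n(C+1)$. We claim that there is a regular $t_1\in[t-C',t)$, $t_1>0$, such that the torsion of ${\cal H}(tH)$ restricts to zero in ${\cal H}(t_1H)$.

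If $t\le C'$, this follows from (2.3). Otherwise apply Lemma 3.2 $4n$ times. A torsion class then restricts to a class $h^{4n}x$. Here $x$ is itself torsion, so $h^{4n}x=0$ by Step 1.

It follows that
$$\beta^+(K,t)\le\dim H^*(Y^+_t/{\bf Z}_2,Y^+_{t_1}/{\bf Z}_2;{\bf F}_2).$$
By Lemma 2.3, the right side is at most twice the number of iterates with period in an interval of length $C'$. By (F), this number is bounded. ∎

### 3.2 The symmetric closed characteristics

**Theorem 3.4.** *There is a symmetric closed characteristic on $\Sigma$. For every symmetric $y\in{\cal T}(\Sigma)$, the index $\bar i(y)$ is even and $\hat i(y)\ge2$.*

**Proof.** Suppose that there is no symmetric orbit. Then every $t$ is regular for the anti-periodic problem, so all restriction maps are isomorphisms. The groups are non-zero by (2.3). This contradicts Lemma 3.2.

For the second assertion we use ${\bf F}_2$-coefficients.

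**Claim 1.** *If $2t$ is regular for the periodic problem, then*
$$\beta^+(2K,2t)\ge\beta^+(K,t)+\beta^-(K,t). \tag{3.2}$$

In fact, for any of these three problems let $\bar Y=Y/{\bf Z}_2$, which lies in the projective space ${\bf P}(E)$. Let $\rho$ be the rank of $H^*({\bf P}(E))\to H^*(\bar Y)$. By (3.1),
$$\dim H^*(\bar Y)=\rho+\beta,\qquad\dim H^*({\bf P}(E),\bar Y)=\dim E-\rho+\beta.$$
The sum of these two dimensions is $\dim E+2\beta$.

The time shift by $\frac12$ is an involution of $({\bf P}(E),\bar Y^+_{2K,2t})$. Let $E=E^+\oplus E^-$ be its eigenspace decomposition. By (2.4), the fixed pair is
$$({\bf P}(E^+),\bar Y^+_{K,t})\sqcup({\bf P}(E^-),\bar Y^-_{K,t}).$$
Adding the absolute and the relative Smith inequalities gives (3.2). Claim 1 is proved.

By Lemma 3.3, $\beta^+$ attains its maximum at some $(K_0,t_0)$. It has the same value for all $t$ in an open interval $I_0$ around $t_0$. By (3.2) and induction on $j$, we get
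$$\beta^-(2^jK_0,t)=0$$
for every $j\ge0$ and all $t\in2^jI_0$ outside a finite set.

For these $t$ we have $H^*(\bar Y_t^-)={\bf F}_2[h]/(h^{\rho(t)})$. The circle acts on $\bar Y_t^-$ without fixed points. So the Euler characteristic vanishes, and $\rho(t)$ is even.

Now cross one critical value, from $t$ to $t'$, inside $2^jI_0$. The restriction map is surjective. Hence $(\bar Y^-_{t'},\bar Y^-_t)$ has Poincaré polynomial $X^{\rho(t)}+\dots+X^{\rho(t')-1}$. By Lemma 2.3, each circle of Morse index $k$ contributes $X^k(1+X)$. So the Morse indices at this critical value are
$$\rho(t),\ \rho(t)+2,\ \dots,\ \rho(t')-2.$$

Thus the indices $\bar i(y^{2m-1})$ are even and strictly increasing in $m$, as long as $(2m-1)\tau_y/2\in2^jI_0$. These intervals are arbitrarily long, and the theorem follows from (2.2). ∎

### 3.3 The two eigenspaces at a large prime

Let $p$ be an odd prime. From now on we use the periodic problem and ${\bf F}_p$-coefficients. For $\epsilon=\pm1$, the superscript $\epsilon$ on a cohomology group denotes the $\epsilon$-eigenspace of $u\mapsto-u$. Put
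$$P^\epsilon_{K,t}(X)=\sum_k\dim H^{k+d_+(K)}(L,U^+_{K,t})^\epsilon\;X^k.$$

Let ${\cal T}^\epsilon$ consist of one orbit from each non-symmetric pair, together with the symmetric orbits $y$ for which $(-1)^{i(y)}=\epsilon$.

**Theorem 3.5.** *There is a constant $B$, depending only on $\Sigma$, such that*
$$P^\epsilon_{K,t}(1)\le B,\qquad P^{-1}_{K,t}(-1)=0 \tag{3.3}$$
*for all $p$ and all admissible $(K,t)$ with $t$ regular.*

*Moreover, for each $\epsilon$ and each $T>0$ there exist $p$, $K$ and an interval $I\subset(C+1,\infty)$ of length $T$ such that*
$$P^\epsilon_{K,t'}-P^\epsilon_{K,t}=(X^2-1)\sum X^{i(y^m)} \tag{3.4}$$
*for all regular $t<t'$ in $I$. The sum runs over the good iterates $y^m$ with $y\in{\cal T}^\epsilon$ and $t<m\tau_y<t'$.*

**Proof.** We carry out the proof in three steps.

**Step 1.** *The contribution of an iterate.*

An orthogonal map $g$ of a Euclidean space $N$ has determinant $(-1)^{\dim N-\dim N^g}$. We apply this to the negative space $N$ at a point of the critical circle of $y^m$.

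The monodromy of the negative bundle is the time shift by $1/m$. By (2.4) and Lemma 2.3, its determinant is $(-1)^{i(y^m)-i(y)}$. So a good iterate contributes $X^{i(y^m)}(1+X)$ to the relative cohomology, in the shifted grading. The other iterates contribute nothing. A non-symmetric pair gives one such contribution in each eigenspace.

Let $y$ be symmetric. The map $g:u\mapsto-u(\cdot+\frac1{2m})$ fixes the critical circle pointwise. By (2.4), Lemma 2.3 and Theorem 3.4,
$$\det(g|_N)=(-1)^{i(y^m)-\bar i(y)}=(-1)^{i(y^m)}.$$
The monodromy is $g^2$, so $y^m$ is good. Time shifts act trivially on cohomology. Hence $u\mapsto-u$ acts on the contribution of $y^m$ as $g$ does, that is, by $(-1)^{i(y)}$.

So the $\epsilon$-eigenspace receives $X^{i(y^m)}(1+X)$ exactly for the good iterates of the orbits in ${\cal T}^\epsilon$.

The first part of (3.3) follows from Lemmas 2.3 and 3.2 together with (2.3) and (F). For the second part, note that $P^{-1}_{K,t}=0$ for small $t$ by (2.3), and that each contribution vanishes at $X=-1$.

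**Step 2.** *Intervals of maximal rank.*

Choose $p$ with $p\min_y\tau_y>(q+2)T$, and let ${\bf Z}_p$ act by time shifts. It acts trivially on cohomology, because the action extends to the circle. Let $h_p$ generate $H^2(B{\bf Z}_p)$, and put
$$W_t=H^*_{{\bf Z}_p}(L,U^+_{K,t})^\epsilon.$$

The spectral sequence of the Borel construction converges to $W_t$. Its $E_2$-term is $H^*(B{\bf Z}_p)\otimes H^*(L,U^+_{K,t})^\epsilon$, which is a free ${\bf F}_p[h_p]$-module of rank $2P^\epsilon_{K,t}(1)$. By localization and (2.4), $W_t$ has rank $2P^\epsilon_{K/p,t/p}(1)$. Hence
$$P^\epsilon_{K,t}(1)\ge P^\epsilon_{K/p,t/p}(1). \tag{3.5}$$
If equality holds, the spectral sequence degenerates, since a first non-zero differential would lower the rank. Then $W_t$ is free over ${\bf F}_p[h_p]$, with shifted Poincaré series $P^\epsilon_{K,t}/(1-X)$.

By (3.3), $P^\epsilon_{K,t}(1)$ attains its maximum for some $K_0$ and all $t$ in an open interval $I_0$. So equality holds in (3.5) for $K=p^jK_0$ and all regular $t\in p^jI_0$, for every $j\ge1$.

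An interval of length $(q+2)T$ contains at most $q$ of the numbers $pm\tau_y$. For large $j$ we can therefore choose an interval $I\subset p^jI_0\cap(C+1,\infty)$ of length $T$ which contains none of them.

**Step 3.** *Verification of (3.4).*

We may assume that exactly one critical value lies between $t$ and $t'$. The iterates $y^m$ at this value have $p\nmid m$, so ${\bf Z}_p$ acts freely on their circles. The quotients are again circles. Since $p$ is odd, orientability is unchanged on passing to the quotients.

By Step 1, $H^*_{{\bf Z}_p}(U^+_{t'},U^+_t)^\epsilon$ has shifted Poincaré series $\sum X^{i(y^m)}(1+X)$. In particular it is a torsion module, and the connecting map from it to the free module $W_{t'}$ vanishes. So the sequence
$$0\to W_{t'}\to W_t\to H^*_{{\bf Z}_p}(U^+_{t'},U^+_t)^\epsilon\to0$$
is exact. Comparing Poincaré series gives (3.4). ∎

## 4. Multiplicity of closed characteristics

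### 4.1 Estimates of the mean indices

Fix $\epsilon$ and an interval $I$ from Theorem 3.5. We represent $P^\epsilon_{K,t}$ by *counters* placed on ${\bf Z}$. The number of counters at $k$ is the coefficient of $X^k$.

Formula (3.4) says that at time $m\tau_y$, a good iterate of $y\in{\cal T}^\epsilon$ moves one counter from $i(y^m)$ to $i(y^m)+2$. Simultaneous moves are performed in increasing order of their indices. Each of them is then possible, because the resulting polynomial has non-negative coefficients.

There are at most $B$ counters. Each keeps the parity of its position, and it is moved only by orbits of that parity.

**Lemma 4.1.** *(i) Every $y\in{\cal T}(\Sigma)$ has $\hat i(y)>0$.*

*(ii) There is a constant $C_1$, depending only on $\Sigma$, such that no counter rests during a subinterval of $I$ of length $C_1$.*

*(iii) Let $y\in{\cal T}^\epsilon$. Suppose that on arbitrarily long intervals $I$ there is at most one counter with the parity of $y$. Then $\hat i(y)\ge1$.*

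**Proof.** (i) Replacing $y$ by $-y$ if necessary, choose $\epsilon$ with $y\in{\cal T}^\epsilon$. Counters only move upwards. So moves made at increasing times from non-increasing positions involve distinct counters. If $\hat i(y)\le0$, then by (2.1) every sufficiently long $I$ contains $B+1$ such moves by iterates of $y$. This is impossible.

(ii) Let $t\in I$ be regular. By Lemmas 3.2 and 2.3, each occupied position equals $i(y^m)+1$ or $i(y^m)+2$ for some iterate with $t-C-1<m\tau_y<t$. By (2.1), this position is within a bounded distance of $t\,\hat i(y)/\tau_y$. By (i), for a given position and a given $y$, this confines $t$ to an interval of bounded length. There are only $q$ choices of $y$, so (ii) follows.

(iii) Consecutive good iterates of $y$ with periods in $I$ move the same counter. So their indices increase by at least $2$. By (2.1), $\kappa_y\hat i(y)\ge2$. ∎

**Lemma 4.2.** *Suppose that ${\cal T}^\epsilon$ contains at most one orbit of a given parity. Then on every sufficiently long interval $I$ there is at most one counter of that parity.*

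**Proof.** If there is no such orbit, Lemma 4.1 (ii) shows that there is no such counter. So let $y$ be the only orbit of that parity. Put
$$\kappa=\kappa_y,\qquad \delta=\kappa\,\hat i(y),\qquad f(m)=\sum_j(1-2\{m\theta_j\}).$$

Suppose that there are exactly $r\ge1$ counters of this parity on a sequence of intervals whose lengths tend to infinity. We must show that $r=1$. Below, $m$ runs over the integers $m\equiv1\pmod\kappa$, which number the good iterates.

**Claim 2.** *We have $r\delta=2$. Moreover, on each of these intervals*
$$4f(m)=S(m+\kappa)-S(m)+c_I, \tag{4.1}$$
*where $c_I$ is a constant, and $S$ and $c_I$ are bounded independently of $I$.*

In fact, let $k_1(m),\dots,k_r(m)$ be the positions of the counters just before time $m\tau_y$. Put
$$x_a(m)=k_a(m)+n+1-m\,\hat i(y).$$
Only $y$ moves these counters. So by Lemma 4.1 (ii) and (2.1), the $x_a(m)$ are bounded independently of $I$.

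When $m$ increases by $\kappa$, one of the $x_a$ changes from $f(m)$ to $f(m)+2-\delta$. All the others decrease by $\delta$. Thus $\sum_ax_a$ changes by $2-r\delta$ at each step. Boundedness forces $r\delta=2$, and so $\sum_ax_a$ is constant on $I$.

For $S=\sum_ax_a^2$ we then get
$$S(m+\kappa)-S(m)=4f(m)-2\delta\sum_ax_a+(2-\delta)^2+(r-1)\delta^2.$$
Claim 2 is proved.

For $\xi\in{\bf R}$, let $\hat f(\xi)$ be the mean value of $f(m)e(-m\xi)$ over $m\equiv1\pmod\kappa$. We use the Fourier series
$$1-2\{x\}=\sum_{l\ne0}\frac{e(lx)}{\pi\sqrt{-1}\,l}.$$
Each sequence $m\theta_j$ is equidistributed modulo $1$, uniformly in the starting point. So the partial sums of this series approximate $f$ in mean square over all long intervals. The mean $\hat f(\xi)$ therefore exists uniformly in the position of the interval, and
$$\hat f(\xi)=\sum_j\ \sum_{l\ne0,\ \kappa(l\theta_j-\xi)\in{\bf Z}}\frac{e(l\theta_j-\xi)}{\pi\sqrt{-1}\,l}. \tag{4.2}$$
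For each $j$ the inner sum has at most one term.

**Claim 3.** *$\hat f(\xi)=0$ for all $\xi$.*

Suppose that $\hat f(\xi)\ne0$. By (4.2), $\xi$ is irrational. Consider those $j$ for which
$$\xi=a_j\theta_j+b_j\quad\text{with } a_j,b_j\in{\bf Q}.$$
Only these $j$ can contribute to $\hat f(k\xi)$ for $k\ne0$. Let $N$ be a common denominator of all these $a_j$ and $b_j$.

The index $j$ contributes to $\hat f(k\xi)$ exactly when $l=ka_j$ and $\kappa kb_j$ are integers. The numerator of its term is then $e(-kb_j)$. For $k\equiv1\pmod N$, both conditions and the numerator are the same as for $k=1$. Hence
$$\hat f(k\xi)=\hat f(\xi)/k,\qquad k\equiv1\pmod N. \tag{4.3}$$

Let $s_I(k)$ be the average of $S(m)e(-mk\xi)$ over the good iterates in $I$. Summation by parts in (4.1) gives, for each fixed $k\ge1$,
$$4\hat f(k\xi)=\bigl(e(\kappa k\xi)-1\bigr)\,s_I(k)+o(1)\quad\text{as }|I|\to\infty.$$
Any finitely many of the sequences $m\mapsto e(mk\xi)$ are asymptotically orthonormal. Since $S$ is uniformly bounded, Bessel's inequality and (4.3) yield
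$$\sum_{k\ge1,\ k\equiv1\ ({\rm mod}\,N)}\frac{|\hat f(\xi)|^2}{k^2\,\|\kappa k\xi\|^2}<\infty. \tag{4.4}$$

Chebyshev's theorem (Theorem 440 of [HaW]) states that for irrational $\vartheta$ and any real $\alpha$, there are infinitely many integers $x>0$ with $\|x\vartheta-\alpha\|<3/x$. Apply it with $\vartheta=\kappa N\xi$ and $\alpha=-\kappa\xi$, and put $k=1+Nx$. Then $k\|\kappa k\xi\|\le3(N+1)$ for infinitely many $k\equiv1\pmod N$. This contradicts (4.4), and Claim 3 is proved.

Since $f$ is a mean square limit of trigonometric polynomials, Claim 3 shows that $f^2$ has mean value zero. By Claim 2, $\hat i(y)=2/(r\kappa)$. So by (2.1), $f$ takes its values in $\frac1{r\kappa}{\bf Z}$. Hence $f$ vanishes on a set of good iterates of density one.

In particular, $f(m)=f(m+\kappa)=0$ for some good $m$. For this $m$,
$$i(y^{m+\kappa})-i(y^m)=\delta=2/r.$$
The left side is an even integer. Therefore $r=1$. ∎

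### 4.2 Proofs of the main theorems

**Proof of Theorem 1.2.** We may assume (F). By Lemma 4.1 (i), all mean indices are positive. By Theorem 3.4, the symmetric orbits have mean index at least $2$. In view of Theorem 2.1, it remains to prove that $\hat i(y)\ge1$ for every odd non-symmetric $y$.

*Case 1. There is at most one odd non-symmetric pair.*

Take $\epsilon=1$. All symmetric orbits in ${\cal T}^{\epsilon}$ are even, so ${\cal T}^{\epsilon}$ contains at most one odd orbit. By Lemma 4.2, there is at most one odd counter on long intervals. Lemma 4.1 (iii) gives the required bound.

*Case 2. There is at most one even non-symmetric pair.*

Take $\epsilon=-1$. All symmetric orbits in ${\cal T}^{\epsilon}$ are odd, so ${\cal T}^{\epsilon}$ contains at most one even orbit. By Lemma 4.2, there is at most one even counter on long intervals. By the second part of (3.3), the numbers of even and odd counters are equal. So there is also at most one odd counter. Every odd non-symmetric pair is represented in ${\cal T}^{\epsilon}$, and Lemma 4.1 (iii) again gives the bound.

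In both cases Theorem 2.1 yields $q\ge n$. ∎

**Proof of Theorem 1.1.** Suppose that ${}^\#{\cal T}(\Sigma)<n$. By Theorem 1.2, $\Sigma$ carries at least two even and at least two odd non-symmetric pairs. These give eight closed characteristics. Theorem 3.4 supplies a symmetric one. Hence ${}^\#{\cal T}(\Sigma)\ge9$. ∎

**Remark 4.3.** The argument of Lemma 4.2 does not extend to two orbits. Let $a,b>0$ be irrational numbers such that $1/a+1/b=r$ is an integer. For each integer $j\ge1$, exactly $r$ of the numbers $ma$ and $mb$, $m\ge1$, lie in $(j,j+1)$. So the index sequences $2[ma]$ and $2[mb]$, at the times $ma$ and $mb$, move $r$ counters according to (3.4). Their mean indices $2a$ and $2b$ can be arbitrarily small. This is why our proof stops at nine closed characteristics.
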